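\documentclass[11pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb,enumitem,algorithm}
\usepackage[authoryear,round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\let\hat\widehat

\begin{document}

\title{Node-Private Graphon Estimation at the Minimax Rate\\ With Penalized and Constrained Least Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A published network analysis should describe the population without exposing the ties of any one person. Node differential privacy makes this requirement precise. In this paper we study its cost for estimating a step graphon, or stochastic block model, from a graph on $n$ vertices when every block has measure at least $1/k$. The known guarantees require $k\ll\sqrt n$, and the known algorithms run in polynomial time only for bounded $k$. For fixed $\epsilon$, polynomially small $\delta$ and density scale $\rho\ge n^{-1/6}$, we show that the minimax squared error under $(\epsilon,\delta)$-node privacy is
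$\min\{1,\sqrt{k/n}+k^4/(\rho n^3)\}$ up to logarithmic factors, and that it is attained in polynomial time for all $k$. In dense graphs the threshold for consistent estimation is therefore $k\approx n^{3/4}$, whereas no procedure with $\delta=0$ can go beyond $k\approx\sqrt n$. Our procedure selects a partition of the vertices through a sequence of penalized least squares fits. Each fit carries a constraint that bounds its sensitivity on every graph and is inactive on typical graphs.
\end{abstract}

\section{Introduction}

Networks of friendships, contacts and transactions are among the most sensitive data that statisticians analyze. The scientific interest usually lies in their large-scale structure, while the disclosure risk lies in the ties of individuals. Differential privacy \citep{DMNS} gives a way to separate the two. Its strong form for networks, \emph{node privacy} \citep{BBDS,KNRS}, requires the output distribution to change little when all edges at one vertex are replaced. This is hard to achieve because a vertex is both a record and a part of every other record.

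A standard summary of large-scale structure is a stochastic block model with $k$ blocks, viewed as a step graphon. Without privacy, its estimation from a graph on $n$ vertices is well understood \citep{GLZ,KTV,MS}. For dense graphs the minimax squared error is of order $\sqrt{k/n}$, so almost linearly many blocks can be estimated. The first node-private estimator is due to \citet{BCS}. \citet{BCSZ} sharpened its analysis and obtained the non-private rate plus a cost of privacy whose main term is $k^2\log n/(n\epsilon)$. That estimator takes exponential time. \citet{CDDHLS} obtained comparable guarantees in polynomial time for each fixed $k$, and \citet{SU} treated the case of one block.

To our knowledge, two questions have remained open. (i) What is the minimax rate under node privacy when $k$ grows, and in particular is $k\ll\sqrt n$ necessary? (ii) Is there an accurate node-private estimator whose running time is polynomial in both $n$ and $k$?

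We answer both for $(\epsilon,\delta)$-privacy and blocks of measure at least $1/k$. We first give a polynomial-time procedure whose squared error, for fixed $\epsilon$ and up to logarithmic factors, is
\[
\sqrt{\frac kn}+\frac{k}{\rho n}+\frac{k^4}{\rho n^3}\,,
\]
where $\rho$ is the scale of the edge probabilities. Second, we show that no private procedure can avoid the first or the third term. The middle term is dominated by the others when $\rho\ge n^{-1/6}$, so the rate is then minimax. For dense graphs, the range of consistent estimation grows from $k\approx n^{1/2}$ to $k\approx n^{3/4}$. The range in which privacy costs only logarithmic factors grows from $k\approx n^{1/3}$ to $k\approx n^{5/7}$. Both new exponents are optimal.

Our approach comes from the work of \citet{LCSSF} on private model selection in linear regression. They combine a penalty with a norm constraint. The constraint bounds the sensitivity on all data sets, but it does not bind under the statistical model, so utility can be analyzed for the unconstrained fit. Where only a local sensitivity bound is available, they certify it privately before calibrating noise to it. We use the first device to select a partition of the vertices, and the second to release the edge densities between its parts. The new observation is that a box-constrained ridge fit with the adjacency matrix as design confines the influence of a vertex almost entirely to its own coordinate.

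Several other ingredients are borrowed. Our intermediate guarantee is a form of joint differential privacy \citep{KPRU}. The iteration is related to the noisy power method \citep{HP} and to the shrinking clipping radii of \citet{BDKU}. Clustering a random projection before estimating centers is common in private clustering \citep{GKM}; we use the shifted grids of \citet{Chan} and thresholded histograms \citep{BNS}. Our two tests follow \citet{DL}, with sliding thresholds as in \citet{BHS} and \citet{JSW}. The utility proof uses series expansions of eigenvectors \citep{EKYY,EBW} and the fact that privacy limits overfitting \citep{DFHPRR}. The lower bound combines fingerprinting and score attacks \citep{BUV,CWZ} with random patterns of the kind used by \citet{KTV} and \citet{MS}.

Section 2 collects the privacy tools. Section 3 describes the procedure and its privacy guarantee. Section 4 states the upper and lower bounds, and Section 5 discusses what is left open. All proofs are in Section 6.

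\section{Differential privacy}

\subsection{Definition}

We identify a graph on $[n]=\{1,\dots,n\}$ with its adjacency matrix $A$. Two graphs \emph{agree outside} $S\subseteq[n]$ if they induce the same graph on $S^c$. They are \emph{neighbors} if they agree outside a single vertex. Two random variables are \emph{$(\epsilon,\delta)$-close} if their laws satisfy $\mu(O)\le e^\epsilon\mu'(O)+\delta$ and $\mu'(O)\le e^\epsilon\mu(O)+\delta$ for all measurable $O$.

\begin{definition}[Node privacy]
A randomized procedure is \emph{$(\epsilon,\delta)$-node private} if its outputs on any two neighboring graphs are $(\epsilon,\delta)$-close.
\end{definition}

No model for the graph enters this definition. Models are used only to assess utility.

\subsection{Designing node-private algorithms}

Throughout, $C$ and $c$ denote positive absolute constants. For $n\ge2$ and $\delta\in(0,1)$ put
\[
L=\lceil C_0\log(n/\delta)\rceil\,,
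\]
where $C_0$ is a sufficiently large absolute constant. In particular, $L$ exceeds any numerical constant that appears below. We call two random variables \emph{very close} if they are $(L^{-2},e^{-L})$-close.

\paragraph{Adding Gaussian noise.} Two vectors at Euclidean distance at most $s$ become very close after independent centered Gaussian noise with standard deviation at least $sL^3$ is added to each coordinate \citep[Theorem A.1]{DR}.

\paragraph{Adding bounded noise.} For $1\le s\le 2L^5$, \emph{noise of order $s$} has density proportional to $\exp(-|x|/(sL^2))$ on $[-sL^4,sL^4]$. Two integer vectors at $\ell_1$ distance at most $s$ become very close after such noise is added independently to each coordinate. Indeed, the density ratio is at most $\exp(L^{-2})$ on the common support, and the remaining probability is at most $se^{1-L^2}\le e^{-L}$.

\paragraph{Testing a sensitivity bound.} For an integer $t\ge0$, the instruction $\mathrm{Test}(t,s)$ adds noise of order $s$ to $t$ and halts the procedure if the result exceeds $sL^4$. It never halts if $t=0$, and it always halts if $t>2sL^4$.

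\paragraph{A generic scheme with hidden states.} Some of our intermediate values cannot be released, so we use the following form of composition.

\begin{proposition}\label{pro:hidden}
Suppose a procedure has at most $M$ steps, each of which appends an item to a record and updates a hidden state. Fix two inputs. Assume that, for every value of the record so far and every pair of hidden states compatible with it under the respective inputs, the next items are very close. Then the complete records are $(ML^{-2},Me^{-L})$-close.
\end{proposition}

A standard subsampling argument lets us concentrate on $\epsilon=1$.

\begin{proposition}\label{pro:sub}
Let $\epsilon\le1$ and $N=\lfloor\epsilon n/2\rfloor$. Apply a $(1,\delta)$-node private procedure to the graph induced by a uniformly random ordered sample of $N$ distinct vertices. The result is $(\epsilon,\delta)$-node private.
\end{proposition}

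\section{A Node-Private Estimation Procedure}

\subsection{Background: Block models and graphons}

A \emph{step graphon} $W=(p,B)$ consists of a probability vector $p$ of block measures and a symmetric matrix $B$ with entries in $[0,1]$. Let $\mathcal W_k$ be the class of step graphons with $p_a\ge1/k$ for every block $a$. Its members have at most $k$ blocks, and it contains all graphons with $k$ equal blocks.

Given $\rho\in(0,1]$, the graph is generated by drawing labels $z_1,\dots,z_n$ independently from $p$, and then drawing independently
\begin{equation}\label{eq:model}
A_{uv}=A_{vu}\sim\mathrm{Bernoulli}(\rho B_{z_uz_v})\,,\qquad u<v\,,
\end{equation}
with $A_{uu}=0$. The names of the blocks are not identifiable, so the loss is
\[
d^2(W,W')=\min_\Gamma\sum_{a,a',b,b'}\Gamma_{aa'}\Gamma_{bb'}(B_{ab}-B'_{a'b'})^2\,,
\]
where $\Gamma$ ranges over the couplings of $p$ and $p'$. The pseudometric $d$ is the one usually written $\delta_2$ \citep{Lov}. It is at most one, and a maximal coupling gives
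\begin{equation}\label{eq:weights}
d^2\big((p,B),(p',B)\big)\le\|p-p'\|_1\,.
\end{equation}

\subsection{Towards node-private estimation}

To see where the rate comes from, suppose that $\rho=1$ and that $k$ equal blocks are known. A typical vertex has edge density within $\sqrt{k/n}$ of the expected value towards each block. Removing it changes $O(k)$ empirical block densities by about $(k/n)^{3/2}$ each, a Euclidean change of $k^2/n^{3/2}$. Gaussian noise at this scale gives squared error $k^4/n^3$.

Two difficulties remain. The blocks are unknown and may be arbitrarily similar, so one vertex could change an estimated partition everywhere. Also, the calculation is valid only for typical graphs.

\subsubsection{Sensitivity of penalized and constrained least squares}

For $y\in\R^n$ and $\tau>0$, the ridge criterion $\frac12\|x-y\|^2+\frac12\|Ax/\tau\|^2$ has a minimizer whose residual is $y-x=Fy$, where
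\[
F=A^2(A^2+\tau^2I)^{-1}.
\]
The filter $F$ keeps the directions in which $A$ is large and damps the others. To control its sensitivity, we define the constrained fit $x(A,y,\beta)$ as the first component of the unique saddle point of
\begin{equation}\label{eq:fit}
\min_{\|x\|_\infty\le\beta}\ \max_{\|\eta\|_\infty\le\beta}\ \tfrac12\|x-y\|^2+\tau^{-1}\eta^TAx-\tfrac12\|\eta\|^2\,.
\end{equation}
This is constrained least squares with a Huber penalty on $Ax/\tau$. If neither constraint binds, it is the ridge fit.

\begin{lemma}[Sensitivity of the constrained fit]\label{lem:fit}
Let $A,A'$ have maximum degree at most $2\Delta$ and agree outside $S$, and let $y_{S^c}=y'_{S^c}$. Then
\[
\big\|x(A,y,\beta)_{S^c}-x(A',y',\beta)_{S^c}\big\|\le 4|S|\beta\sqrt\Delta/\tau\,.
\]
\end{lemma}

Thus, once $\tau\gg\sqrt\Delta$, the total effect of one vertex on all the others is smaller than the bound $\beta$ on a single coordinate.

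\subsubsection{Algorithms}

The public inputs are $n,k,\rho,\delta$. If $\rho n<L^{24}k$, or if the procedure halts at any point, it returns the zero graphon. We assume from now on that $\rho n\ge L^{24}k$, and set
\begin{gather*}
m=\frac n{2k},\qquad \Delta=2\rho n,\qquad \tau=L^{10}\sqrt\Delta,\qquad J=\lceil\tfrac12\log_2m\rceil,\\
\beta_j=L2^{-j},\qquad r=2^{-J}\tau,\qquad h=L(L+1)r\,.
\end{gather*}
Then $m,\Delta\ge L^{24}/2$, $J\le L/4$, and
\begin{equation}\label{eq:r}
\frac{\tau}{2\sqrt m}\le r\le\frac\tau{\sqrt m}\,,\qquad \frac1{\sqrt m}\le\frac r{L^{10}}\,,\qquad r^2\le4L^{20}\rho k\,.
\end{equation}
We write $[y]_\beta$ for $y$ with each coordinate clipped to $[-\beta,\beta]$. Algorithm 1 selects a partition, which stays confidential. Algorithm 2 uses it to produce the estimate.

\begin{algorithm}[t]
\caption{Partition Selection via Penalized Constrained Least Squares}
\begin{enumerate}[leftmargin=*]
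\item Let $t_1$ be the least integer $t\ge0$ such that at most $t$ vertices have degree above $\Delta+t$. Run $\mathrm{Test}(t_1,1)$. Delete all edges at vertices of degree above $\Delta+t_1$, and call the trimmed graph $A$.
\item Draw $y^0\sim N(0,I_n)$, and for $j=1,\dots,J$ set
\[
y^j=y^{j-1}-x(A,y^{j-1},\beta_j)+N(0,4^{-j}I_n)\,.
\]
Form the column $A[y^J]_{\beta_J}+N(0,r^2I_n)$. Do all this $L$ times independently, and let $Y_u\in\R^L$ be row $u$ of the resulting matrix.
\item For $i=0,\dots,L$, partition $\R^L$ into half-open cubes of side $h$, with a corner at $iLr(1,\dots,1)$. Add noise of order $2L^5$ to the number of points $Y_u$ in each cube. Keep the cubes whose noisy count is at least $3m/4$.
\item Among the midpoints of all kept cubes, choose by a fixed greedy rule a maximal family $c_1,\dots,c_K$ with pairwise $\ell_\infty$ distances greater than $h$. Halt if there is none. Let $\ell_u$ be the first index of an $\ell_\infty$-nearest center to $Y_u$, and let $V_j=\{u:\ell_u=j\}$.
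\end{enumerate}
\end{algorithm}

\begin{algorithm}[t]
\caption{Release of Block Sizes and Densities}
\begin{enumerate}[leftmargin=*,start=5]
\item Let $\hat a_j$ be $a_j=|V_j|$ plus noise of order $2L^5$.
\item Define profiles $\phi_u\in\R^K$ by $\phi_u(l)=\hat a_l^{-1/2}\sum_{v\in V_l}A_{uv}$. Let $H_t$ be the graph joining $u$ and $v$ when $\ell_u=\ell_v$ and $\|\phi_u-\phi_v\|>L^3r+8t/\sqrt m$. Let $t_2$ be the least integer $t\ge0$ such that $H_t$ has no matching with more than $t$ edges. Run $\mathrm{Test}(t_2,L^5)$. Let $\mathcal I$ be the set of vertices not covered by a fixed maximum matching of $H_{t_2}$.
\item Let $X_{jl}$ be $\sqrt{\hat a_j\hat a_l}$ times the average of $A$ over $(\mathcal I\cap V_j)\times(\mathcal I\cap V_l)$. Let $G$ be a $K\times K$ matrix of independent $N(0,L^{32}r^2/m)$ entries. Symmetrize the matrix with entries $(X_{jl}+G_{jl})/(\rho\sqrt{\hat a_j\hat a_l})$ and clip it to $[0,1]$, obtaining $\hat B$. Return $\hat W=(\hat p,\hat B)$, where $\hat p_j=\hat a_j/\sum_l\hat a_l$.
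\end{enumerate}
\end{algorithm}

Noise of order $2L^5$ is at most $2L^9\le m/8$ in size. Hence a kept cube contains at least $m/2$ points, and only nonempty cubes need to be examined. All points in the cube around $c_j$ receive label $j$. So on every input that reaches step 5,
\begin{equation}\label{eq:sizes}
a_j\ge m/2\,,\qquad K\le4k\,,\qquad \tfrac34a_j\le\hat a_j\le\tfrac54a_j\,,\qquad \hat a_j\ge m/4\,.
\end{equation}

\begin{lemma}[Local sensitivity of the block densities]\label{lem:local}
Consider two runs with the same $\hat a$, whose trimmed graphs and labels $\ell_u$ agree outside a set $S$ with $|S|\le L^5$. Then $|t_2-t_2'|\le L^5$. If $t_2,t_2'\le2L^9$, then also
$\|X-X'\|_F\le L^{13}r/\sqrt m$.
\end{lemma}

Define the \emph{record outside $S$} to consist of the test outcomes, the coordinates outside $S$ of all $y^j$ and all columns in step 2, the kept cubes, $\hat a$, and $X+G$. It determines $\hat W$ and the labels $\ell_u$ for $u\notin S$.

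\begin{theorem}[Privacy]\label{thm:privacy}
Let two graphs agree outside a vertex $w$. Let $S$ consist of $w$ and the vertices whose degree, in either graph, exceeds that graph's threshold $\Delta+t_1$. Then the two records outside $S$ are $(1,\delta/n^3)$-close. In particular, $\hat W$ is $(1,\delta)$-node private.
\end{theorem}

The procedure solves $LJ$ convex quadratic programs in $O(n)$ variables and at most $n$ maximum matching problems. Its running time is therefore bounded by a fixed polynomial in $n$ and $\log(1/\delta)$, whatever the value of $k$. As usual, we assume that continuous noise can be sampled exactly.

\subsection{Choosing the tuning parameters}

The radii $\beta_j$ are just large enough not to bind under the model. The filter removes most of the noise from earlier rounds, so the radius and the new noise can be halved in each round. This continues until the scale $m^{-1/2}$, which is the size of a coordinate of the signal. The inputs $\rho$ and $1/k$ are public bounds on the edge probabilities and the block measures. Privacy holds whether or not these bounds are correct.

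\section{Utility Analysis}

\paragraph{Notation.} For $\epsilon\in(0,1]$, let $\hat W_\epsilon$ be the result of running Algorithms 1 and 2 on the subsample of Proposition \ref{pro:sub}, with $N$ in place of $n$. If $N<2$, it is the zero graphon. This estimator is $(\epsilon,\delta)$-node private. Expectations are taken over the graph and the procedure.

\paragraph{Assumptions.} We make two assumptions.
\begin{itemize}
\item[\textbf{A0}.] (Model) The graph follows \eqref{eq:model} with a known scale $\rho$.
\item[\textbf{A1}.] (Block measures) $W\in\mathcal W_k$ for a known $k\le n$.
\end{itemize}
No separation between blocks and no eigenvalue condition is assumed, so the true partition need not be recoverable.

\subsection{Utility of the procedure}

\begin{theorem}\label{thm:upper}
Under A0--A1, for all $\epsilon\in(0,1]$ and $\delta\in(0,1)$,
\[
\E\,d^2(\hat W_\epsilon,W)\le C\left\{\sqrt{\frac k{\epsilon n}}+\frac{k\log^{24}(n/\delta)}{\rho\,\epsilon n}+\frac{k^4\log^{52}(n/\delta)}{\rho\,\epsilon^3n^3}\right\}.
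\]
\end{theorem}

\subsection{Limits of any private procedure}

\begin{theorem}\label{thm:lower}
There are absolute constants $k_0$ and $c>0$ with the following property. If $k_0\le k\le n$, $\rho,\epsilon\in(0,1]$ and $0\le\delta\le n^{-2}$, then every $(\epsilon,\delta)$-node private estimator $\hat W$ satisfies
\[
\sup_{W\in\mathcal W_k}\E\,d^2(\hat W,W)\ge c\min\left\{1,\ \sqrt{\frac kn}+\frac{k^4}{\rho\,\epsilon^2n^3}\right\}.
\]
If $\delta=0$ and $k^2\ge32\epsilon n$, the supremum is at least $c$.
\end{theorem}

The term $\sqrt{k/n}$ is the non-private bound of \citet{KTV}. We include a proof only because $\mathcal W_k$ is smaller than their class.

\begin{corollary}
Fix $\epsilon\in(0,1]$ and let $\delta=n^{-b}$ for a fixed $b\ge2$. Suppose $k_0\le k\le n$, and that $\rho\ge n^{-1/6}$ or $k\ge n^{2/3}$. Then the minimax risk over $\mathcal W_k$ under $(\epsilon,\delta)$-node privacy is
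\[
\min\left\{1,\ \sqrt{\frac kn}+\frac{k^4}{\rho n^3}\right\}
\]
up to a power of $\log n$, and it is attained in polynomial time.
\end{corollary}

Indeed, $k/(\rho n)$ is at most $k^4/(\rho n^3)$ if $k\ge n^{2/3}$, and at most $\sqrt{k/n}$ if $k\le n^{2/3}$ and $\rho\ge n^{-1/6}$. For example, with $\rho=1$ and $k=n^{2/3}$, our error is $n^{-1/6}$ up to logarithms, as it is without privacy. Every estimator with $\delta=0$ has constant error in this case.

\section{Discussion}

The barrier at $k\approx\sqrt n$ in earlier work is real for $\delta=0$, but it moves to $k\approx n^{3/4}$ once a small $\delta$ is allowed. As in \citet{LCSSF}, the constraint in our fit has no statistical purpose. It provides the worst-case guarantee, and the utility proof then deals with a linear Gaussian recursion.

Our results concern rates. The logarithmic factors have not been optimized and are far too large for practical use, so we report no experiments. When $\epsilon\to0$ the bounds do not match; for example, their last terms scale as $\epsilon^{-3}$ and $\epsilon^{-2}$. When $\rho<n^{-1/6}$, the term $k/(\rho n)$ can dominate. It is the rate of non-private spectral methods \citep{Xu}, and there is evidence that polynomial-time methods cannot improve on it for estimating edge probabilities \citep{LG}, but we do not claim it is minimax. Finally, the estimator of \citet{BCSZ} also has guarantees for graphons that are not step functions. Extending our rate to such graphons, or to models with many very small blocks, would require an analysis in which the constraint binds.

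\section{Appendix: Proof details}

\subsection{Proofs}

\begin{proof}[Proof of Proposition \ref{pro:hidden}]
Given the record so far, the law of the next item is a mixture over hidden states. The inequalities defining closeness hold for each pair of hidden states, so they hold for the mixtures. At a record that is impossible under one input, define its conditional law to be that of the other input; this changes neither distribution. The claim now follows because the parameters $\epsilon$ and $\delta$ add under adaptive composition \citep[Theorem B.1]{DR}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:sub}]
Let the graphs differ at $w$, put $q=N/n$, and fix an output event. Let $\mu_1,\mu_1'$ be its probabilities under the two graphs given that $w$ is sampled, and $\mu_0$ its common probability otherwise. Replacing $w$ in the sample by a random unsampled vertex gives a neighboring graph. Hence $\mu_1\le e\min(\mu_1',\mu_0)+\delta$, and so $\mu_1-\mu_1'\le(e-1)\min(\mu_1',\mu_0)+\delta$. It follows that
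\[
q\mu_1+(1-q)\mu_0\le\{1+q(e-1)\}\{q\mu_1'+(1-q)\mu_0\}+\delta\,,
\]
and $1+q(e-1)\le e^\epsilon$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fit}]
Let $(x,\eta)$ and $(x',\eta')$ be the saddle points, and let $T=S^c$. Put $f=A_{TS}\eta_S/\tau$ and $g=A_{TS}x_S/\tau$, and define $f',g'$ likewise. By the constraints and the degree bound, each of these four vectors has norm at most $|S|\beta\sqrt{2\Delta}/\tau$. The feasible sets are products, so optimality in the coordinates $T$ gives
\[
\langle x_T-y_T+A_{TT}\eta_T/\tau+f,\ x_T'-x_T\rangle\ge0\,,\qquad
\langle \eta_T-A_{TT}x_T/\tau-g,\ \eta_T'-\eta_T\rangle\ge0\,.
\]
Add these to the two inequalities with primed and unprimed quantities exchanged. The terms containing the common symmetric matrix $A_{TT}$ cancel, leaving
\[
\|x_T-x_T'\|^2+\|\eta_T-\eta_T'\|^2\le-\langle f-f',x_T-x_T'\rangle+\langle g-g',\eta_T-\eta_T'\rangle\,.
\]
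By Cauchy--Schwarz, $\|x_T-x_T'\|\le(\|f-f'\|^2+\|g-g'\|^2)^{1/2}\le4|S|\beta\sqrt\Delta/\tau$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
By \eqref{eq:sizes}, one vertex contributes a vector of norm at most $2/\sqrt m$ to a profile. So $\|\phi_u-\phi_u'\|\le4|S|/\sqrt m$ for $u\notin S$, and every edge of $H'_{t+|S|}$ that avoids $S$ is an edge of $H_t$. At most $|S|$ edges of a matching meet $S$. Hence $t_2'\le t_2+|S|$, and symmetrically.

Now let $t_2,t_2'\le2L^9$ and $\mathcal I^\circ=(\mathcal I\cap\mathcal I')\setminus S$. This set omits at most $b=9L^9$ vertices, and $b\le a_j/4$ for all $j$. Write $X(\mathcal R,\mathcal C)$ for the matrix in step 7 computed with rows in $\mathcal R$ and columns in $\mathcal C$. The matrix $X(\mathcal I^\circ,\mathcal I^\circ)$ is the same in both runs.

Fix $\mathcal C\in\{\mathcal I,\mathcal I^\circ\}$, and let $\psi_u(l)$ be $\sqrt{\hat a_l}$ times the average of $A_{uv}$ over $v\in\mathcal C\cap V_l$. Then
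\[
\psi_u(l)=\frac{\hat a_l}{|\mathcal C\cap V_l|}\Big(\phi_u(l)-\hat a_l^{-1/2}\sum_{v\in V_l\setminus\mathcal C}A_{uv}\Big).
\]
The prefactor is at most 2, and the subtracted vector has norm at most $2b/\sqrt m$. No edge of $H_{t_2}$ lies inside $\mathcal I$. So for $u,u'\in\mathcal I\cap V_j$, by \eqref{eq:r},
\[
\|\psi_u-\psi_{u'}\|\le2\big\{L^3r+(16L^9+4b)/\sqrt m\big\}\le3L^3r\,.
\]
Row $j$ of $X(\mathcal R,\mathcal C)$ is $\sqrt{\hat a_j}$ times the average of $\psi_u$ over $\mathcal R\cap V_j$. Passing from $\mathcal R=\mathcal I$ to $\mathcal R=\mathcal I^\circ$ removes $b_j$ terms from this average, where $\sum_jb_j\le b$. The row therefore moves by at most
\[
\sqrt{\hat a_j}\,\frac{b_j}{|\mathcal I\cap V_j|}\,3L^3r\le\frac{12b_jL^3r}{\sqrt m}\,.
\]
Thus $\|X(\mathcal I,\mathcal C)-X(\mathcal I^\circ,\mathcal C)\|_F\le12bL^3r/\sqrt m$. Apply this with both choices of $\mathcal C$ in both runs, and use $X(\mathcal I^\circ,\mathcal I)=X(\mathcal I,\mathcal I^\circ)^T$. This gives $\|X-X'\|_F\le48bL^3r/\sqrt m\le L^{13}r/\sqrt m$.
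\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:privacy}]
We check the hypothesis of Proposition \ref{pro:hidden} step by step. Rewiring $w$ changes every other degree by at most one, so $|t_1-t_1'|\le1$ and the first test outcomes are very close. If both runs pass, then $t_1,t_1'\le2L^4$. In that case $|S|\le L^5$, and the trimmed graphs agree outside $S$ and have maximum degree at most $2\Delta$.

The vector $y^0$ does not depend on the data. Given $y^{j-1}_{S^c}$ and any two values of the hidden $y^{j-1}_S$, Lemma \ref{lem:fit} bounds the distance between the two means of $y^j_{S^c}$ by $4L^{-4}2^{-j}\le L^{-3}2^{-j}$. The two means of the final column, restricted to $S^c$, differ by at most $2|S|\beta_J\sqrt{2\Delta}\le L^{-3}r$. In both cases the Gaussian noise suffices.

Given the record, the points $Y_u$ and later the labels $\ell_u$ can differ only for $u\in S$. So the counts in each grid, and the vector $(a_j)$, differ by at most $2L^5$ in $\ell_1$. Lemma \ref{lem:local} covers the second test and, if both runs pass it, the matrix $X+G$. There are at most $L(J+2)+L+5\le L^2$ steps, and $L^2e^{-L}\le\delta/n^3$.
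\end{proof}

For the utility proof, condition on the labels $z$. Let $P_{uv}=\rho B_{z_uz_v}$ for all $u,v$, including $u=v$. Put $E=A-P$ and $\theta=L\sqrt\Delta$. We write $A_u,P_u,E_u$ for rows, and $n_a$ for the number of vertices in block $a$.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
The subsample follows model \eqref{eq:model} with $N$ vertices. Either $N\ge\epsilon n/4$ and $N\ge2$, or the bound is trivial. So it suffices to prove the bound with $\epsilon=1$ for $\hat W$ itself. If $\rho n<L^{24}k$, it follows from $d\le1$.

Otherwise, Claims 1--5 in Section \ref{sec:detail} give an event of probability at least $1-C/n$, determined before the entries of $G$ are drawn, on which the following hold. Nothing is trimmed, the procedure does not halt, $\mathcal I=[n]$, $\|E\|\le\theta$, and
\begin{equation}\label{eq:tight}
\|P_u-P_v\|\le4L^2r\quad\text{whenever }\ell_u=\ell_v\,.
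\end{equation}
The complement contributes at most $C/n$ to the risk. On the event, we pass from $\hat W$ to $W$ through the graphons $W_1=((a_j/n)_j,\hat B)$ and $W_2=((n_a/n)_a,B)$. By \eqref{eq:weights} and \eqref{eq:sizes},
\[
d^2(\hat W,W_1)\le CkL^9/n\,,\qquad \E\,d^2(W_2,W)\le\sum_a\sqrt{p_a/n}\le\sqrt{k/n}\,.
\]
Let $Q$ be the orthogonal projection onto vectors that are constant on each $V_j$. Couple the blocks of $W_1$ and $W_2$ through a uniformly random vertex. Symmetrizing and clipping do not increase the distance to $P/\rho$, and $a_ja_l\le2\hat a_j\hat a_l$. Hence
\[
d^2(W_1,W_2)\le\frac1{n^2}\sum_{u,v}(\hat B_{\ell_u\ell_v}-B_{z_uz_v})^2
\le C\,\frac{\|QPQ-P\|_F^2+\|QEQ\|_F^2+\|G\|_F^2}{\rho^2n^2}\,.
\]
By \eqref{eq:tight}, $\|QPQ-P\|_F\le2\|QP-P\|_F\le8L^2r\sqrt n$. Since $Q$ has rank at most $4k$, $\|QEQ\|_F^2\le4k\theta^2$. The conditional mean of $\|G\|_F^2$ is at most $16k^2L^{32}r^2/m$. Substituting $r^2\le4L^{20}\rho k$ bounds the expected contribution of $d^2(W_1,W_2)$ by $CL^{24}k/(\rho n)+CL^{52}k^4/(\rho n^3)$. The triangle inequality completes the proof.
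\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We use the $q\times q$ pattern $R$ and the family $\mathcal B$ of Claims 6 and 7. In each part we replace $\hat W$ by a nearest member of the family under consideration. This preserves privacy and increases the squared loss by a factor of at most four.

\emph{The term $k^4/(\rho\epsilon^2n^3)$.} Take $q=\min(k,\lceil n^{3/4}\rceil)$ equal blocks and let $M=q(q+1)/2$. Draw $B\in\mathcal B$ by choosing the $s_{ab}$, $a\le b$, independently with density $f(s)=8\sin^2(4\pi s)$ on $[0,1/4]$. This density vanishes at the endpoints, and $\int f'^2/f=64\pi^2$. Let $\alpha=q^{-2}\E\|\hat B-B\|_F^2$. By Claim 7, the maximum risk of the original estimator is at least $\alpha/240$. We may assume $\alpha\le1/(512\pi^2)$, as otherwise we are done. Define
\[
\xi_{uv}=\frac{A_{uv}-\rho B_{z_uz_v}}{B_{z_uz_v}(1-\rho B_{z_uz_v})}\,,\qquad
T_u=\sum_{v\ne u}(\hat B-B)_{z_uz_v}\,\xi_{uv}\,.
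\]
Given $(B,z)$, the $\xi_{uv}$ with $u<v$ are independent and centered, with $|\xi_{uv}|\le64$ and variance at most $64\rho$. In particular $|T_u|\le16n$.

Given $z$, the derivative of the log-likelihood in $B_{ab}$ is the sum $\sigma_{ab}$ of the $\xi_{uv}$ over pairs $u<v$ with $\{z_u,z_v\}=\{a,b\}$. Integration by parts in $s_{ab}$ gives
\[
\E\big[(\hat B_{ab}-B_{ab})\{\sigma_{ab}+f'(s_{ab})/f(s_{ab})\}\big]=1\,.
\]
Summing over $a\le b$ and applying Cauchy--Schwarz,
\begin{equation}\label{eq:corr}
\sum_u\E T_u\ge2\Big(M-\sqrt{64\pi^2Mq^2\alpha}\Big)\ge M\ge q^2/2\,.
\end{equation}
Next, resample the edges at $u$ given $(B,z)$, and let $\hat B'$ be the estimate on the new graph. Define $T_u'$ like $T_u$, with $\hat B'$ in place of $\hat B$ and the original $\xi_{uv}$. Given $(B,z)$, the matrix $\hat B'$ is independent of these $\xi_{uv}$ and has the law of $\hat B$. Thus $\E T_u'=0$ and
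\[
\sum_u\E T_u'^2\le64\rho\,\E\sum_{a,b}n_an_b(\hat B_{ab}-B_{ab})^2\le256\rho n^2(\alpha+n^{-4})\,,
\]
because $\pr(\max_an_a>2n/q)\le qe^{-n/(3q)}\le n^{-4}$ when $k_0$ is large. Given $B$, $z$ and both graphs, $T_u$ and $T_u'$ are $(\epsilon,\delta)$-close. Integrating their upper and lower tails gives
\[
\E T_u\le\E T_u'+(e^\epsilon-1)\E|T_u'|+32n\delta\,.
\]
With \eqref{eq:corr} and Cauchy--Schwarz, this yields
\[
q^2/2\le32\epsilon\sqrt{\rho n^3(\alpha+n^{-4})}+32n^2\delta\,.
\]
Since $n^2\delta\le1$ and $q$ is large, $\alpha\ge cq^4/(\rho\epsilon^2n^3)$. If $q<k$, the last ratio is at least one. This proves the bound $c\min\{1,k^4/(\rho\epsilon^2n^3)\}$.

\emph{The term $\sqrt{k/n}$.} Take $q=2\lfloor k/4\rfloor$, $B=R$ and $\gamma=10^{-5}\sqrt{q/n}$. For $\omega\in\{\pm1\}^{q/2}$, give blocks $2i-1$ and $2i$ the measures $(1\pm\gamma\omega_i)/q$. These graphons lie in $\mathcal W_k$. By Claim 7, their squared distances are at least $\gamma/(60q)$ times the Hamming distances between the sign vectors. Changing one sign changes the law of $z$, and hence that of $A$, by Kullback--Leibler divergence at most $9n\gamma^2/q<1/2$. By Pinsker's inequality, under a uniform $\omega$ any estimator gets each sign wrong with probability at least $1/4$. The risk is therefore at least $c\gamma$. The larger of the two bounds proved so far gives the first assertion.

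\emph{The case $\delta=0$.} Take $q=k$ equal blocks and $M=k(k+1)/2$. The Varshamov--Gilbert bound provides at least $e^{M/8}$ vectors $s\in\{0,1/4\}^M$ at pairwise Hamming distance at least $M/4$. By Claim 7, the corresponding graphons are separated by a constant. If the maximum risk were below a small enough constant, each would be identified with probability at least $1/2$. Every graph is at most $n$ rewirings from the empty graph. On the empty graph, each of these outputs would then have probability at least $e^{-\epsilon n}/2$. This forces $k^2/16\le\epsilon n+\log2$, which is false when $k^2\ge32\epsilon n$ and $k\ge k_0$.
\end{proof}

\subsection{Further proof details}\label{sec:detail}

Claims 1--5 assume A0--A1 and $\rho n\ge L^{24}k$. We write $\|\cdot\|_{2,\infty}$ for the largest Euclidean norm of a row. Let $\Psi$ be the matrix whose columns are the indicators of the nonempty true blocks, normalized to length one.

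We use the matrix Bernstein inequality \citep[Theorem 1.6]{Tropp}. If $Z_i$ are independent centered $d_1\times d_2$ matrices with $\|Z_i\|\le b$, and both $\|\sum\E Z_iZ_i^T\|$ and $\|\sum\E Z_i^TZ_i\|$ are at most $\nu$, then
\[
\pr\Big(\big\|\textstyle\sum_i Z_i\big\|\ge t\Big)\le(d_1+d_2)\exp\{-t^2/(2\nu+2bt/3)\}\,.
\]
Since $\theta\le\Delta$, for fixed vectors $x_v$ of dimension at most $n$ and norm at most $b$ it gives
\begin{equation}\label{eq:bern}
\pr\Big(\Big\|\sum_{v\ne u}E_{uv}x_v\Big\|>\theta b\ \Big|\ z\Big)\le2ne^{-L^2/2}.
\end{equation}

\textbf{Claim 1.} With probability at least $1-1/n$, the following event $\mathcal E$ holds: all $n_a\ge m$, all degrees are at most $\Delta$, $\|E\|\le\theta$, and
\[
\|E^j\Psi\|_{2,\infty}\le(2\theta)^j/\sqrt m\quad\text{for all }j\ge0\,.
\]
On $\mathcal E$, step 1 neither halts nor changes the graph.

\begin{proof}
By Chernoff's bounds, the first two properties fail with probability at most $ke^{-m/4}+ne^{-\Delta/6}$. The diagonal of $E$ has norm at most one. Matrix Bernstein for the off-diagonal part shows that the third property fails with probability at most $2ne^{-L^2/8}$.

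For $T\subseteq[n]$, let $E_{[T]}$ be $E$ with the rows and columns in $T$ set to zero. Its norm is at most $\|E\|$. Fix $u\notin T$ and let $T'=T\cup\{u\}$. Expand $E_{[T]}^j$ as a sum over walks from $u$, and split each walk at its last visit to $u$:
\[
(E_{[T]}^j\Psi)_u=(E_{[T]}^j)_{uu}\Psi_u+\sum_{i=0}^{j-1}(E_{[T]}^i)_{uu}\sum_{v\notin T'}E_{uv}\,(E_{[T']}^{j-i-1}\Psi)_v\,.
\]
Given $z$, the matrix $E_{[T']}$ is independent of row $u$. By \eqref{eq:bern}, the inner sum has norm at most $\theta\|E_{[T']}^{j-i-1}\Psi\|_{2,\infty}$, except with probability $2ne^{-L^2/2}$. There are at most $\exp(C\log^2n)$ choices of $u$, of $T$ with $|T|\le J$, and of an exponent at most $J$. So all these bounds hold together, except with probability $e^{-L^2/4}$.

We now show by induction on $j$ that $\|E_{[T]}^j\Psi\|_{2,\infty}\le(2\theta)^j/\sqrt m$ whenever $|T|+j\le J$. For $j=0$ this follows from $n_a\ge m$. For $j\ge1$ the rows in $T$ vanish, and the other rows have norm at most
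\[
\theta^j\Big(1+\sum_{i=0}^{j-1}2^{j-i-1}\Big)\big/\sqrt m=(2\theta)^j/\sqrt m\,.
\]
For $j>J$, use $\|E^j\Psi\|\le\theta^j$ and $2^j\ge\sqrt m$.
\end{proof}

\textbf{Claim 2.} Let $\Pi$ be the projection onto the eigenvectors of $A$ whose eigenvalues exceed $4\theta$ in absolute value. On $\mathcal E$, every $u$ satisfies $\Pi_{uu}\le16/m$ and $\|\Pi E_u\|\le8\theta/\sqrt m$.

\begin{proof}
Write $\Pi=UU^T$ with $AU=U\Lambda$. Then $U=PU\Lambda^{-1}+EU\Lambda^{-1}$. The first term has norm at most 2 and columns in the range of $\Psi$, so it equals $\Psi D$ with $\|D\|\le2$. Iterating gives $U=\sum_{j\ge0}E^j\Psi D\Lambda^{-j}$. By Claim 1,
\[
\|U\|_{2,\infty}\le\frac2{\sqrt m}\sum_{j\ge0}2^{-j}=\frac4{\sqrt m}\,,\qquad
\|EU\|_{2,\infty}\le\frac{4\theta}{\sqrt m}\sum_{j\ge0}2^{-j}=\frac{8\theta}{\sqrt m}\,.\qedhere
\]
\end{proof}

\textbf{Claim 3.} Given $(z,A)$ in $\mathcal E$, with probability at least $1-1/n$ no constraint or clipping in step 2 binds, and for all $u,v$,
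\begin{equation}\label{eq:sketch}
\|P_u-P_v\|\le\|Y_u-Y_v\|_\infty+Lr\,,\qquad \|Y_u-Y_v\|_\infty<Lr\ \text{ if }z_u=z_v\,.
\end{equation}

\begin{proof}
Run step 2 with the same noise, but without constraints or clipping. Then $y^j\sim N(0,\Sigma_j)$, where $\Sigma_0=I$ and $\Sigma_j=F^2\Sigma_{j-1}+4^{-j}I$. These matrices are functions of $A$, and $F^{2j}\preceq\Sigma_j\preceq2I$. On the kernel of $\Pi$ we have $F\preceq(16\theta^2/\tau^2)I\preceq I/4$, so induction gives $\Sigma_j\preceq2\cdot4^{-j}I$ there. Therefore
\begin{equation}\label{eq:cov}
F^{2j}\preceq\Sigma_j\preceq2\Pi+2\cdot4^{-j}I\,.
\end{equation}
For $j\le J$ we have $1/m\le4\cdot4^{-j}$. By Claim 2, each coordinate of $y^j$ has variance at most $130\cdot4^{-j}$.

The unconstrained saddle point in round $j$ is $x=(I-F)y^{j-1}$ and $\eta=\tau A(A^2+\tau^2I)^{-1}y^{j-1}$. Both multipliers are functions of $A$ of norm at most one, so both vectors have covariance at most $\Sigma_{j-1}$. Hence a coordinate of either exceeds $\beta_j$ in size with probability at most $2e^{-cL^2}$. The same holds for $y^J$ and $\beta_J$. By a union bound, the constrained and unconstrained runs coincide except with probability $1/(2n)$.

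In the unconstrained run, for $u\ne v$, the $L$ coordinates of $Y_u-Y_v$ are independent $N(0,\sigma^2)$, where
\[
\sigma^2=\|\Sigma_J^{1/2}(A_u-A_v)\|^2+2r^2.
\]
By \eqref{eq:cov}, Claim 2 and \eqref{eq:r}, $\|\Sigma_J^{1/2}E_u\|^2\le130\theta^2/m\le r^2/4$. If $z_u=z_v$, then $P_u=P_v$ and $\sigma\le2r$. So the second part of \eqref{eq:sketch} fails for this pair with probability at most $2Le^{-L^2/8}$.

For the first part, an eigenvalue $\lambda$ of $A$ gives an eigenvalue of $(I-F^J)A$ of size at most $\min(|\lambda|,J\tau^2/|\lambda|)\le\sqrt J\tau$. Also $P_u=(A-E)\bar e$, where $\bar e$ is the uniform probability vector on the block of $u$ and $\|\bar e\|\le m^{-1/2}$. Hence
\[
\|(I-F^J)P_u\|\le(\sqrt J\tau+\theta)/\sqrt m\le2(\sqrt J+1)r\,.
\]
The lower bound in \eqref{eq:cov} now gives
\[
\sigma\ge\|F^J(P_u-P_v)\|-r\ge\|P_u-P_v\|-Lr\,.
\]
Finally, $\|Y_u-Y_v\|_\infty<\sigma$ has probability at most $0.7^L$. A union bound over pairs finishes the proof.
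\end{proof}

\textbf{Claim 4.} If $\mathcal E$ and \eqref{eq:sketch} hold, then step 4 does not halt and \eqref{eq:tight} holds.

\begin{proof}
The points $Y_u$ of a true block span less than $Lr$ in each coordinate. Each coordinate therefore splits them in at most one of the $L+1$ grids. There are only $L$ coordinates, so in some grid the whole block lies in one cube. That cube has count at least $m$ and is kept. By maximality, its midpoint is within $h$ of a center. Hence every $Y_u$ is within $3h/2$ of its center. If $\ell_u=\ell_v$, then \eqref{eq:sketch} gives $\|P_u-P_v\|\le3h+Lr\le4L^2r$.
\end{proof}

\textbf{Claim 5.} On the events of Claims 1 and 3, apart from a further event of probability at most $1/n$, we have $t_2=0$. In that case step 6 does not halt and $\mathcal I=[n]$.

\begin{proof}
The labels depend on $E$, so we use privacy to decouple them from one row. Fix $u$, and let $e_1,\dots,e_K$ be the standard basis of $\R^K$. Call a record outside $\{u\}$ \emph{bad} if it reaches step 5 and
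\[
\Big\|\sum_{v\ne u}E_{uv}\,\hat a_{\ell_v}^{-1/2}e_{\ell_v}\Big\|>\frac{2\theta}{\sqrt m}\,.
\]
For fixed $(z,A)$ this is a fixed set of records. Let $A^\circ$ be $A$ with the edges at $u$ deleted. On $\mathcal E$ neither graph is trimmed, so Theorem \ref{thm:privacy} applies with $S=\{u\}$. Averaging over $(z,A)$ gives
\[
\pr(\mathcal E,\ \text{the record from $A$ is bad})\le e\,\pr(\text{the record from $A^\circ$ is bad})+n^{-3}.
\]
Given $z$, the record from $A^\circ$ is independent of $E_u$. By \eqref{eq:sizes} and \eqref{eq:bern}, the probability on the right is at most $2ne^{-L^2/2}$. So, except with probability $1/n$, the record from $A$ is bad for no $u$.

In that case the contribution of $E_u$ to $\phi_u$, including its diagonal entry, has norm at most $2(\theta+1)/\sqrt m\le r$. By \eqref{eq:sizes} and Cauchy--Schwarz, the linear map from rows to profiles has norm at most $\sqrt{4/3}$. If $\ell_u=\ell_v$, then \eqref{eq:tight} gives $\|\phi_u-\phi_v\|\le5L^2r+2r\le L^3r$. Thus $H_0$ has no edges.
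\end{proof}

The last two claims construct graphons that relabeling cannot bring close together. For a permutation $\pi$, let $|\pi|$ be the number of points it moves.

\textbf{Claim 6.} For all sufficiently large $q$ there is a symmetric $R\in\{0,1\}^{q\times q}$ such that, for all permutations $\pi,\pi'$ of $[q]$,
\[
\#\{(a,b):R_{ab}\ne R_{\pi(a)\pi'(b)}\}\ge q(|\pi|+|\pi'|)/60\,.
\]

\begin{proof}
Choose $R$ uniformly at random. By symmetry, assume $s=|\pi|\ge|\pi'|$ and $s\ge1$. If $\pi(a)\ne a$ and $b\ne\pi(a)$, then $R_{ab}$ and $R_{\pi(a)\pi'(b)}$ are different random bits. This gives $s(q-1)$ comparisons, and each bit occurs in at most four of them. A greedy choice yields at least $s(q-1)/7$ comparisons on disjoint bits. By Hoeffding's inequality, at least a quarter of these are mismatches, except with probability $e^{-s(q-1)/56}$. There are at most $q^{4s}$ pairs of permutations for each $s$, so the total failure probability is below one for large $q$. Finally, $s(q-1)/28\ge2sq/60$ for $q\ge15$.
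\end{proof}

\textbf{Claim 7.} Let $\mathcal B$ be the set of symmetric matrices with $B_{ab}=\frac18+\frac12R_{ab}+s_{ab}$, where $s_{ab}\in[0,\frac14]$.
\begin{enumerate}[label=(\alph*)]
\item For uniform $p$ and $B,B'\in\mathcal B$, we have $d^2((p,B),(p,B'))\ge\|B-B'\|_F^2/(60q^2)$.
\item If all entries of $p$ and $p'$ are within $\gamma/q$ of $1/q$, where $\gamma\le10^{-5}$, then $d^2((p,R),(p',R))\ge\|p-p'\|_1/240$.
\end{enumerate}

\begin{proof}
(a) By Birkhoff's theorem, a coupling of two uniform laws is a mixture of permutations. Its cost is the mean of $q^{-2}\sum_{a,b}(B_{ab}-B'_{\pi(a)\pi'(b)})^2$ over two independent draws $\pi,\pi'$ from the mixture. Fix these draws. A pair $(a,b)$ that they do not move contributes $(B_{ab}-B'_{ab})^2$ to the sum. There are at most $q(|\pi|+|\pi'|)$ moved pairs, and each has $(B_{ab}-B'_{ab})^2\le1/16$. By Claim 6, at least $q(|\pi|+|\pi'|)/60$ of them are mismatches of $R$, each contributing at least $1/16$. So the sum is at least $\|B-B'\|_F^2/60$.

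(b) Let $\Gamma$ be a coupling with cost $\kappa(\Gamma)$ and off-diagonal mass $\mu$. Since $\mu\ge\|p-p'\|_1/2$, it suffices to show that $\kappa(\Gamma)\ge\mu/120$.

Suppose $\mu<180\gamma$. Claim 6, applied to a transposition and the identity, shows that any two rows of $R$ differ in at least $q/60$ columns. The diagonal mass of $\Gamma$ on those columns is at least $(1-\gamma)/60-\mu\ge1/120$. Hence $\kappa(\Gamma)\ge\mu/120$.

Suppose $\mu\ge180\gamma$. Add to $\Gamma$ a nonnegative matrix of total mass $\gamma$ so that all marginals become $(1+\gamma)/q$, and divide by $1+\gamma$. The result $\bar\Gamma$ couples two uniform laws and has off-diagonal mass $\bar\mu\ge\mu/(1+\gamma)$. Birkhoff's theorem and Claim 6 give $\kappa(\bar\Gamma)\ge\bar\mu/30$. Therefore
\[
\kappa(\Gamma)\ge(1+\gamma)^2\kappa(\bar\Gamma)-3\gamma\ge\mu/30-3\gamma\ge\mu/60\,.\qedhere
\]
\end{proof}

\end{document}
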